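\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mf}[1]{{\mathfrak #1}}
\newcommand{\mb}[1]{{\mathbf #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\e}{\varepsilon}
\newcommand{\CAP}{\operatorname{Cap}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Condensed zero-range processes on growing sets]
{Meta-stability of condensed zero-range processes on growing sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the motion of the condensate of a zero-range process
started in local equilibrium when the number of sites grows with the
number of particles. Reversibility is not assumed. In the
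thermodynamic limit the result holds for every exponent $\alpha>2$,
every supercritical density, every dimension and every finite range
jump law. It was known for $\alpha>20$ and symmetric nearest neighbor
jumps in dimension one. The density may also diverge, or approach the
critical one at any polynomial speed strictly inside the condensed
regime.
\end{abstract}

\maketitle

\section{Introduction}

In a zero-range process, identical particles hop on a set $S$ of $L$
sites. A site $x$ holding $k$ particles sends one of them to $y$ at
rate $g(k)r(x,y)$, where $r$ is the rate matrix of a random walk on
$S$. We fix $\alpha>1$ and take
\[
g(0)=0\;,\qquad g(1)=1\;,\qquad
g(k)=\Big(\frac k{k-1}\Big)^\alpha\quad\text{for } k\ge2\;.
\]
Suppose that the walk preserves the uniform measure. The stationary
state with $N$ particles is then the law of $L$ independent variables
with distribution
\[
\mu(0)=\frac1\Gamma\;,\qquad \mu(k)=\frac1{\Gamma k^\alpha}
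\quad\text{for }k\ge1\;,\qquad \Gamma=1+\sum_{k\ge1}k^{-\alpha}\;,
\]
conditioned to have sum $N$. For $\alpha>2$ the mean $\rho$ of $\mu$ is
finite. At densities larger than $\rho$, almost all of the $N-\rho L$
particles in excess sit on one site, the condensate \cite{jmp,gss,al}.

Beltr\'an and Landim \cite{bl08} proved that, on a fixed complete
graph, the position of the condensate becomes Markovian in the time
scale $N^{1+\alpha}$. The case of a fixed set $S$ is by now well
understood. Reversible walks were treated in \cite{bl12}, where the
limiting rates are identified as multiples of the capacities of the
walk. Landim \cite{l14} treated the totally asymmetric walk for
$\alpha>3$, and Seo \cite{s19} general walks for $\alpha>2$. For
non-reversible walks and $\alpha>1$ see \cite{s21} and the two-species
theorem of Kim and Lee \cite{kl26}. Symmetric walks with $\alpha=1$ are
covered in \cite{lms23,lms25}.

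Much less is known when $L\to\infty$. For $N/L\to\rho'>\rho$ and
$\alpha>2$, Godr\`eche and Luck \cite{gol} predicted, from a Markovian
ansatz and simulations, that the condensate moves in the time scale
$L^\alpha$ on the complete graph and on the asymmetric ring, and in the
scale $L^{1+\alpha}$ on the symmetric ring. Bovier and Neukirch
\cite{bn} estimated the exit rates of a reversible model at diverging
density. To our knowledge, the only limit theorem at finite density is
due to Armend\'ariz, Grosskinsky and Loulakis \cite{agl17}. They proved
convergence to a L\'evy process for the symmetric nearest neighbor walk
on the ring, when $\alpha>20$.

In this article we remove the restrictions on the exponent, on the
dimension and on the symmetry. Theorem \ref{t1} approximates the
position of the condensate by an explicit Markov chain, with a
polynomial error, for a large class of walks. Theorem \ref{t2} gives
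the scaling limit on every discrete torus. In particular, the three
time scales predicted in \cite{gol} hold for all $\alpha>2$. A new
limit appears in dimension two: if the drift has a rational direction,
the jumps of the condensate are not uniformly distributed.

In one respect \cite{agl17} is stronger: there the process may start
from any configuration of an explicit well. We start it from the
stationary measure conditioned on a well, from any law with bounded
density with respect to this measure, or from any configuration outside
a set of vanishing conditional measure.

Several ingredients come from earlier work. The representation
\eqref{form} of the Dirichlet form, and test functions built from the
profile $\int u^\alpha(1-u)^\alpha du$ and the equilibrium potentials
of the walk, go back to \cite{bl12}; see \cite{l14,s19} for
non-reversible versions. Deducing meta-stability from a Poisson or
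resolvent equation tested against such a function is the approach of
\cite{or,lms25,kl26}. The main new ingredient is a replacement lemma,
Lemma \ref{rep}, which needs no mixing time and no sector condition. On
the ring with a drift, where the sector constant diverges, its proof
uses the drift itself. Combined with a duality between $L^1$ and
$L^\infty$, the lemma makes it unnecessary to prove that the process
equilibrates inside a well.

\section{Notation and Results}

\subsection{The underlying walk}
For each $N$, let $S$ be a set with $L\ge2$ elements and let $r$ be
irreducible jump rates on $S$ such that $r(x,x)=0$ and
\[
\sum_y r(x,y)\;=\;\sum_y r(y,x)\;\le\;1\qquad\text{for all }x\in S\;.
\]
The dependence on $N$ is omitted from the notation. Denote by $P_z$ the
law of the walk started at $z$ and by $H_A$ the entry time in a set
$A$. For $f,v:S\to\bb R$ put
\[
\mf d(f,v)=\sum_{z,z'}r(z,z')\,v(z)\{f(z)-f(z')\}\;,\qquad
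\mf d(f)=\mf d(f,f)\;.
\]
This form vanishes if either argument is constant, and
$\mf d(f)=\frac12\sum r(z,z')\{f(z)-f(z')\}^2$. For $x\ne y$, the
capacity of the walk and the resistance of its symmetric part are
\[
c(x,y)=\sum_z r(x,z)P_z[H_y<H_x]\;,\qquad
R(x,y)=\sup_{f}\frac{\{f(x)-f(y)\}^2}{\mf d(f)}\;,
\]
the supremum being over non-constant $f$. Let $R=\max_{x\ne y}R(x,y)$
and $\bar c=L^{-1}\sum_{x\ne y}c(x,y)$.

A \emph{torus walk} is given by $S=(\bb Z/n\bb Z)^d$, $n\to\infty$, and
$r(x,y)=p(y-x)$. Here $p$ is a fixed probability on
$\bb Z^d\setminus\{0\}$ whose support is finite and generates the group
$\bb Z^d$. We write
\[
b=\sum_z p(z)z\;,\qquad \Sigma=\sum_z p(z)zz^{T}\;,\qquad
\lambda(w)=\sum_zp(z)(1-e^{iz\cdot w})\;.
\]

Let $\rho$ be the mean of $\mu$ if $\alpha>2$, and set $\rho=0$ if
$1<\alpha\le2$. The excess mass is $M=N-\rho L$. We always assume that
\begin{equation}\tag*{\bf (H0)}
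M\to\infty\quad\text{and}\quad L\le M^\gamma\quad\text{for large $N$,
where } 0<\gamma<\min\{2,\alpha-1\}\;.
\end{equation}
For $\alpha>2$ this includes the thermodynamic limit
$N/L\to\rho'>\rho$. The bound on $\gamma$ is the natural one: up to
logarithms, $L^{1/\min\{2,\alpha-1\}}$ is the size of the fluctuations
of the total mass under $\mu^{\otimes S}$, and is the scale at which
the condensate emerges (see \cite{agl13}).

The walk is required to satisfy one of the following conditions.
\begin{itemize}
\item[\bf (H1)] $\log R/\log M\to0$.
\item[\bf (H2)] It is a torus walk with $d=1$ and $b=0$.
\item[\bf (H3)] It is a torus walk with $d=1$ and $b\ne0$.
\end{itemize}
Condition {\bf (H1)} holds for a fixed walk. It holds if the symmetric
part has a spectral gap bounded below, as on complete graphs and
expanders, because $R\le2/\text{gap}$. We shall see that it also holds
for all torus walks with $d\ge2$.

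\subsection{Meta-stability}
Let $|\eta|=\sum_x\eta_x$ and $E_N=\{\eta\in\bb N^S:|\eta|=N\}$, and
let $e_x$ be the configuration with a single particle, at $x$. Set
\[
I=\int_0^1u^\alpha(1-u)^\alpha\,du\;,\qquad
\theta=\frac{\Gamma I\,M^{1+\alpha}}{\bar c}\;\cdot
\]
We denote by $\eta(t)$ the zero-range process speeded up by $\theta$.
Its generator is
\[
\mc LF(\eta)=\theta\sum_{x,y}g(\eta_x)r(x,y)
\{F(\eta-e_x+e_y)-F(\eta)\}\;.
\]
Its invariant probability is $\nu(\eta)=\mb P(\eta)/Z$, where
$\mb P=\mu^{\otimes S}$ and $Z=\mb P(E_N)$. We write $\bb E_\eta$ for
expectations of the process started at $\eta$.

Fix the scales
\[
\e=M^{-\delta}\;,\qquad
\delta=\frac{\min\{2,\alpha-1\}-\gamma}{20\alpha}\;,\qquad
\ell=\e^4M\;.
\]
The wells and their complement are
\[
\mc E^x=\{\eta\in E_N:\eta_x>\ell,\ \eta_z\le\ell\text{ for }z\ne x\}\;,
\qquad \mc E=\bigcup_x\mc E^x\;,\qquad \Delta=E_N\setminus\mc E\;.
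\]
Let $\Psi(\eta)$ be the most occupied site, ties being broken by a
fixed order, and let $X_t$ be the index of the last well visited up to
time $t$. For the stationary process, indexed by $t\in\bb R$, let
$J(x,y)$ be the mean number of jumps of $X$ from $x$ to $y$ per unit
time. The reduced chain is the Markov chain on $S$ with generator
\[
\mf Lf(x)=\frac1{\bar c}\sum_{y\ne x}c(x,y)\{f(y)-f(x)\}\;.
\]

\begin{theorem}\label{t1}
Assume {\bf (H0)} and one of {\bf (H1)}--{\bf (H3)}. For all large $N$,
the following hold for every $f:S\to[-1,1]$ and every $t\ge0$:
\begin{align}
&\nu(\Delta)\;\le\;\e^{1/5}\;,\label{ta}\\
&\sum_\eta\nu(\eta)\,\Big|\,\bb E_\eta\big[f(\Psi(\eta(t)))\big]
-(e^{t\mf L}f)(\Psi(\eta))\,\Big|\;\le\;(1+t)\,\e^{1/5}\;,\label{tb}\\
&\Big|\sum_{x\ne y}\Big\{J(x,y)-\frac{c(x,y)}{\bar cL}\Big\}
\{f(y)-f(x)\}^2\Big|\;\le\;\e^{1/5}\;.\label{tc}
\end{align}
\end{theorem}

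In this sense, in the original time units, the condensate jumps from
$x$ to $y$ at rate $c(x,y)/(\Gamma IM^{1+\alpha})$. For $L=2$ this is
the rate computed in \cite[Section 3.2]{bl08}. On the complete graph
with $r=1/L$ one has $c=1/2$, and on the totally asymmetric ring $c=1$.
At density $\rho'>\rho$ the time scale $\theta$ is therefore asymptotic
to $2\Gamma I(\rho'-\rho)^{1+\alpha}L^\alpha$ in the first case, and to
half of this in the second.

\subsection{The condensate on a torus}
Consider a torus walk and let $\bb T^d=(\bb R/\bb Z)^d$. Put $a_n=n$ if
$d=1$ and $b=0$, $a_n=\log n$ if $d=2$ and $b=0$, and $a_n=1$
otherwise. In this last case let
\[
G=\frac1{(2\pi)^d}\int_{[-\pi,\pi]^d}\Re\frac1{\lambda(w)}\,dw\;,
\]
which is positive and, as we shall see, finite. For $u\in(0,1)^d$
define
\[
j(u)=\begin{cases}
\dfrac{\Sigma}{2u(1-u)} & d=1,\ b=0\;,\\[8pt]
\dfrac\pi2\sqrt{\det\Sigma} & d=2,\ b=0\;,\\[6pt]
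\displaystyle\Big\{2G+\sum_{k\in\bb Z^2\setminus\{0\},\ k\cdot b=0}
\frac{1-\cos2\pi k\cdot u}{\pi^2\,k\cdot\Sigma k}\Big\}^{-1}
& d=2,\ b\ne0\;,\\[12pt]
1/(2G) &\text{otherwise}\;.
\end{cases}
\]
Let $Y$ be the L\'evy process on $\bb T^d$ which starts at $0$ and has
generator $f\mapsto\int\{f(\cdot+u)-f(\cdot)\}j(u)\,du$. Let
\[
Y^N_t=\frac1n\,X_{t\,a_n\bar c/L}\;.
\]
This is the rescaled position of the condensate of the original process
at time $t\,\Gamma I\,a_nM^{1+\alpha}/L$.

\begin{theorem}\label{t2}
Consider any torus walk and assume {\bf (H0)}. Suppose that the law of
$\eta(0)$ is bounded by a constant multiple of
$\nu(\,\cdot\,|\,\mc E^0)$. Then $Y^N$ converges in law to $Y$ in the
Skorohod space $D(\bb R_+,\bb T^d)$. Moreover, there are sets
$\mc D_N\subset\mc E^0$ with $\nu(\mc D_N|\mc E^0)\to1$ such that the
convergence holds for every sequence of initial configurations in
$\mc D_N$.
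\end{theorem}

For example, if $d=2$, $p(1,0)=1/2$ and $p(0,\pm1)=1/4$, then
$j(u)=\{2G+4u_2(1-u_2)\}^{-1}$. For $d=1$ and $p(\pm1)=1/2$ we get the
process of \cite{agl17} up to its speed: our constant is half the one
displayed in Theorem 2.2 of the arXiv version of that paper.

From now on $C$ denotes a finite constant which depends only on
$\alpha$, $\gamma$ and $p$. Estimates are claimed for large $N$,
uniformly in the sites and functions involved.

\section{Zero-range processes on tori}

In this section we deduce Theorem \ref{t2} from Theorem \ref{t1}.

\subsection{Capacities}
Since the support of $p$ generates $\bb Z^d$,
\begin{equation}\label{sym}
C^{-1}|w|^2\le\Re\lambda(w)\le C|w|^2\;,\qquad
|\lambda(w)|\ge C^{-1}\{|w|^2+|b\cdot w|\}
\end{equation}
on $[-\pi,\pi]^d$. For $k\ne0$ in $\bb Z^d\cap(-n/2,n/2]^d$ put
$\mf g_n(k)=L^{-1}\Re\{1/\lambda(2\pi k/n)\}$, and let $\mf g_n(k)=0$
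for all other $k$. Then $0\le\mf g_n(k)\le Cn^{2-d}|k|^{-2}$. Solving
the first equation of \eqref{pot} below by Fourier transform gives
\begin{equation}\label{green}
\frac1{c(0,y)}=2\{G_n(0)-G_n(y)\}\;,\qquad
G_n(y)=\sum_k\mf g_n(k)\cos(2\pi k\cdot y/n)\;.
\end{equation}
The same formula for the symmetrized walk shows that $R\le C\log n$ if
$d\ge2$. Hence Theorem \ref{t1} applies to every torus walk. By Lemma
\ref{ring}(b) if $d=1$ and $b=0$, and because $c\le1$ otherwise,
\begin{equation}\label{log}
a_n\bar c/L\;\le\;C\log n\;=\;o(\e^{-1/5})\;.
\end{equation}

\begin{lemma}\label{caplim}
If $\phi$ is continuous on $\bb T^d$ and
$\phi(u)=O(\dist(u,0)^{1/2})$, then
\[
\lim_{n\to\infty}\frac1L\sum_{y\ne0}a_n\,c(0,y)\,\phi(y/n)
=\int_{\bb T^d}\phi(u)j(u)\,du\;.
\]
\end{lemma}

\begin{proof}
We first show that $a_nc(0,\lfloor nu\rfloor)\to j(u)$ in measure. By
Parseval's identity, $L^{-1}\sum_yG_n(y)^2=\sum_k\mf g_n(k)^2$.

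Suppose that $d\ge3$, or that $d=1$ and $b\ne0$. By \eqref{sym},
$\Re(1/\lambda)$ is at most $C|w|^{-2}$ in the first case and is
bounded in the second. So the Riemann sums $G_n(0)$ converge to
$G<\infty$, while
$\sum_k\mf g_n(k)^2\le G_n(0)\max_k\mf g_n(k)\to0$.

If $d=1$ and $b=0$, then $\mf g_n(k)/n\to(2\pi^2\Sigma k^2)^{-1}$ with
a summable bound. It remains to use
$\sum_{k\ge1}k^{-2}(1-\cos2\pi ku)=\pi^2u(1-u)$.

If $d=2$ and $b=0$, then
$\Re(1/\lambda(w))=2/(w\cdot\Sigma w)+O(1/|w|)$. Thus
$G_n(0)=(\pi\sqrt{\det\Sigma})^{-1}\log n+O(1)$, while
$\sum_k\mf g_n(k)^2\le C$.

Finally let $d=2$ and, say, $b_1\ne0$. By \eqref{sym},
\[
\mf g_n(k)\le\frac{C|k|^2}{|k|^4+n^2(b\cdot k)^2}\;\cdot
\]
By this bound and a Taylor expansion of $\lambda$, $\mf g_n(k)$
converges for $k\ne0$ to
$\mf g(k)=\mb 1\{k\cdot b=0\}/(2\pi^2k\cdot\Sigma k)$. The convergence
is dominated in $\ell^2$. Summing first over $k_1$, we see that the
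shell $s\le|k|<2s$ contributes at most $C(1/s+s/n)$ to $G_n(0)$. Hence
the range $s\le|k|\le an$ contributes at most $C(1/s+a)$. On $|k|>an$
we have an ordinary Riemann sum. It follows that $G<\infty$ and
$G_n(0)\to G+\sum_k\mf g(k)$, and \eqref{green} gives the claim.

It remains to check uniform integrability. If $a_n=1$, use $c\le1$. If
$a_n=n$, Lemma \ref{ring}(b) gives $a_nc(0,y)\le C/\dist(y/n,0)$. If
$a_n=\log n$, then $a_nc(0,y)\le C$ unless $G_n(y)>G_n(0)/2$. By
Chebyshev's inequality this happens for a proportion at most
$C(\log n)^{-2}$ of the sites, and there $a_nc\le\log n$.
\end{proof}

\subsection{Proof of Theorem \ref{t2}}
Averaging the initial law over translations does not change the law of
the increments of $Y^N$. By \eqref{ta}, the averaged law is bounded by
a constant multiple of $\nu$. We may thus assume that the law of
$\eta(t)$ has this bound at all times, and study $Y^N-Y^N_0$.

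\smallskip\noindent\textbf{Finite-dimensional distributions.}
The function $x\mapsto e^{2\pi ik\cdot x/n}$ is an eigenfunction of
$(a_n\bar c/L)\mf L$. Since $c$ is symmetric, Lemma \ref{caplim} shows
that its eigenvalue tends to $-\kappa(k)$, where
$\kappa(k)=\int(1-\cos2\pi k\cdot u)j(u)\,du$. Note that
$X_t=\Psi(\eta(t))$ when $\eta(t)\in\mc E$. By \eqref{ta}, \eqref{tb},
\eqref{log} and the Markov property, the conditional expectation of
$\exp\{2\pi ik\cdot(Y^N_{t+s}-Y^N_t)\}$ given the past converges in
$L^1$ to $e^{-s\kappa(k)}$. By induction, the increments of $Y^N$
converge jointly to those of $Y$. The same holds for the stationary
process.

\smallskip\noindent\textbf{Tightness.}
Let $\varrho(u)=\{d^{-1}\sum_i\sin^2\pi u_i\}^{1/4}$. Both
$\varrho(u-u')^2$ and $\varrho(u-u')$ are metrics on $\bb T^d$. Write
$\varrho=(1-q)^{1/4}$ with $q=d^{-1}\sum_i\cos^2\pi u_i$. By the
binomial series, $\varrho$ is a convex combination of the functions
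$1-q^i$, $i\ge1$. Hence
\begin{equation}\label{mix}
\varrho(u)=\sum_k\varpi(k)(1-\cos2\pi k\cdot u)
\end{equation}
for some probability $\varpi$ on $\bb Z^d$. Apply \eqref{tc} to the
sine and the cosine of $2\pi k\cdot x/n$ and average with respect to
$\varpi$. By \eqref{log} and Lemma \ref{caplim}, for the stationary
process,
\[
\lim_{N\to\infty}\bb E\sum_{0<t\le h}\varrho(Y^N_t-Y^N_{t-})
=h\int\varrho\,j\;.
\]
Define the nonnegative variable
\[
Q(s,s')=\sum_{s<t\le s'}\varrho(Y^N_t-Y^N_{t-})
-\varrho(Y^N_{s'}-Y^N_s)\;.
\]
Then $\bb E\,Q(s,s+h)$ converges to
$\sum_k\varpi(k)\{h\kappa(k)-1+e^{-h\kappa(k)}\}$. This is $o(h)$ as
$h\downarrow0$, by dominated convergence, because
$\sum_k\varpi(k)\kappa(k)=\int\varrho j<\infty$.

Let $s\le t_1\le t\le t_2\le s'$, $A=\varrho(Y^N_t-Y^N_{t_1})$ and
$A'=\varrho(Y^N_{t_2}-Y^N_t)$. Since $\varrho^2$ defines a metric,
\[
\varrho(Y^N_{t_2}-Y^N_{t_1})\le(A^2+A'^2)^{1/2}
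\le A+A'-\tfrac12\min\{A,A'\}\;.
\]
The triangle inequality now gives $\min\{A,A'\}\le2Q(s,s')$. Let
$w''(h)$ be the supremum of $\min\{A,A'\}$ over
$0\le t_1\le t\le t_2\le T$ with $t_2-t_1\le h$. Using the intervals
$[ih,(i+2)h]$, $0\le i\le T/h$, we get
\[
\lim_{h\downarrow0}\limsup_{N\to\infty}\bb E\,w''(h)=0\;.
\]
This passes to initial laws bounded by a multiple of $\nu$. The process
$Y$ has no fixed discontinuity. By \cite[Theorem 13.3]{b}, whose proof
applies to vector valued paths, this condition and the convergence of
the finite-dimensional distributions imply convergence in law on each
interval $[0,T]$.

\smallskip\noindent\textbf{Deterministic initial states.}
Let $\Theta$ be a bounded continuous function on the path space and let
$a>0$. The set of $\eta\in\mc E^0$ with
$\bb E_\eta\Theta(Y^N)>\bb E\Theta(Y)+a$ has vanishing conditional
measure. Otherwise, conditioning on it along a subsequence would
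contradict what we just proved. Apply this to $\pm\Theta$, for $\Theta$
in a countable convergence determining family. A diagonal argument
yields $\mc D_N$. \qed

\section{Meta-stability}

We prove here Theorem \ref{t1}. Besides $\ell=\e^4M$, we use the scales
\[
K=\e^3M\;,\qquad \tau=\e^2M\;.
\]
By {\bf (H0)}, and by {\bf (H1)} or Lemma \ref{ring}(a),
\begin{equation}\label{room}
LM^{1-\alpha}\le\e^{20\alpha}\;,\qquad
(L+R)M^{-2}\le C\e^{20\alpha}\;.
\end{equation}
In particular $L\ell^{1-\alpha}\le\e$ and $L\ell^{-2}\le\e$.

Let $\mc R^*v(z)=\sum_{z'}r(z',z)\{v(z')-v(z)\}$ be the generator of
the adjoint walk, so that $\mf d(f,v)=-\sum_zf(z)\mc R^*v(z)$. Let
$h_{xy}(z)$ be the probability that the adjoint walk started at $z$
hits $x$ before $y$. Then $h_{yx}=1-h_{xy}$ and, by Lemma \ref{cap},
\begin{equation}\label{pot}
-\mc R^*h_{xy}=c(x,y)(\mb 1_x-\mb 1_y)\;,\qquad
\mf d(h_{xy})=c(x,y)=c(y,x)\;.
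\end{equation}
Hence $1/R\le c(x,y)\le1$ and $L/(2R)\le\bar c\le L$. By the
Cauchy--Schwarz inequality,
\begin{equation}\label{point}
\mf d(f,\mb 1_z)^2\le2\,\mf d(f)\;.
\end{equation}

Scalar products and $L^1$ norms refer to $\nu$. Let
$D(F,V)=\langle-\mc LF,V\rangle$ and $D(F)=D(F,F)$. For
$\zeta\in E_{N-1}$ put $m(\zeta)=\mb P(\zeta)/Z$ and
$F_\zeta(z)=F(\zeta+e_z)$. Since
$\nu(\zeta+e_z)g(\zeta_z+1)=m(\zeta)$,
\begin{equation}\label{form}
D(F,V)=\theta\sum_{\zeta\in E_{N-1}}m(\zeta)\,\mf d(F_\zeta,V_\zeta)\;.
\end{equation}
For $f:S\to\bb R$ we write $f^\sharp=\sum_xf(x)\mb 1_{\mc E^x}$.

A quantity is \emph{negligible} if it is $o(M^{-k})$ for every $k$. It
remains negligible when multiplied by powers of $L$ or $\theta$.

\subsection{The stationary measure}
The two lemmas of this subsection are versions of the classical one big
jump principle; compare \cite{al}.

Under {\bf (H2)}, a \emph{tent of scale} $a$ is a function
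$z\mapsto\min\{1,(2-\dist(z,z_0)/a)_+\}$, where $a\le L$ is a power of
two and the center $z_0\in\{0,\dots,L-1\}$ is a multiple of $a$. Let
$\mc H$ consist of the constant $1$, the indicators of sites, the
functions $h_{xy}$ and, under {\bf (H2)}, the tents. Let
$\mc S=\{1,2,4,\dots\}\cap[1,3\e M]$. Denote by $\mc O$ the set of
$\eta\in\bb N^S$ which violate one of the following inequalities, for
some $\phi\in\mc H$ or $s\in\mc S$:
\begin{align}
&\Big|\sum_z\phi(z)\big(\eta_z\mb 1\{\eta_z\le\ell\}-\rho\big)\Big|
\le K/10\;,\label{o1}\\
&\Big|\sum_z\phi(z)\big(\eta_z\mb 1\{\eta_z\le K\}-\rho\big)\Big|
\le\tau\;,\label{o2}\\
&\#\{x:\eta_x\ge M/5\}\cdot\#\{y:\eta_y+1\ge s/4\}\le(M/s)^\alpha\;.
\label{o3}
\end{align}

\begin{lemma}\label{typ}
$\mb P(\mc O)$ is negligible.
\end{lemma}

\begin{proof}
Let $t\in\{\ell,K\}$. The mean of $\eta_z\mb 1\{\eta_z\le t\}$ differs
from $\rho$ by at most $Ct^{2-\alpha}\log M$, and its second moment is
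at most $C(1+t^{3-\alpha})\log M$. By \eqref{room}, the sums in
\eqref{o1} and \eqref{o2} have mean $o(t)$ and variance $o(t^2)$. Their
terms are independent and of size $O(t)$. By Bernstein's inequality,
each sum exceeds $t/(10\e)$ in absolute value with probability at most
$2e^{-1/(C\e)}$. Moreover $|\mc H|\le CL^2$.

The two factors in \eqref{o3} are binomial variables, with means at
most $1$ and $(M/s)^{\alpha-1}$. A binomial variable with mean $a$
exceeds $k\ge a$ with probability at most $(ea/k)^k$. Take
$k=(M/s)^{1/2}$ and $k=(M/s)^{\alpha-1/2}$, and recall that
$M/s\ge1/(3\e)$.
\end{proof}

Fix a Lipschitz function $\psi:\bb R\to[0,1]$, equal to $1$ on
$[1/2,2]$ and to $0$ outside $[1/4,3]$. For $F:E_N\to\bb R$, $x\in S$
and $\omega\in\bb N^{S\setminus\{x\}}$, let
\[
F^x(\omega)=\psi\Big(\frac{N-|\omega|}M\Big)\,
F\big(\omega+(N-|\omega|)e_x\big)\;,
\]
understood as $0$ if $|\omega|\ge N$. We use $\mb P$ and $\mb E$ for
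products of $\mu$ over any set of sites, and define
\[
\bar F(x)=\mb E[F^x]\;,\qquad
\bar F_{xy}(k)=\mb E[F^x\,|\,\omega_y=k]\;,\qquad
\mu_M=\frac1{\Gamma M^\alpha}\;\cdot
\]

\begin{lemma}\label{stat}
We have $Z=L\mu_M\{1+O(\e)\}$ and $\nu(\mc E^x)=L^{-1}\{1+O(\e)\}$. If
$|F|\le1$, then
$\langle F,\mb 1_{\mc E^x}\rangle=L^{-1}\{\bar F(x)+O(\e)\}$.
\end{lemma}

\begin{proof}
Let $\mc W$ be the set of $\omega\in\bb N^{S\setminus\{x\}}$ such that
$\max\omega\le\ell$ and $\big||\omega|-\rho L\big|\le K$. By Lemma
\ref{typ} and the bound $L\ell^{1-\alpha}\le\e$, we have
$\mb P(\mc W)\ge1-C\e$. On $\mc W$, $N-|\omega|=M+O(K)$. So
$\omega+(N-|\omega|)e_x\in\mc E^x$ and
$\mu(N-|\omega|)=\mu_M\{1+O(\e)\}$. The other configurations of
$\mc E^x$ violate \eqref{o1}. Therefore
\[
\sum_{\eta\in\mc E^x}\mb P(\eta)F(\eta)=\mu_M\{\bar F(x)+O(\e)\}\;,
\qquad \mb P(\mc E^x)=\mu_M\{1+O(\e)\}\;.
\]
A configuration of $E_N$ with no site above $\ell$ also violates
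\eqref{o1}. On $E_N$ the occupation of one site is determined by the
others. Hence the configurations with two or more sites above $\ell$
have $\mb P$-measure at most $CL^2\ell^{-\alpha}\ell^{1-\alpha}$, which
is at most $C\e L\mu_M$ by \eqref{room}.
\end{proof}

In particular $\nu(\Delta)\le C\e$, which proves \eqref{ta}. It also
follows that $\nu(\mc O)$ and $m(\mc O)$ are negligible. So is
$m\{\zeta:\zeta+e_z\in\mc O\text{ for some }z\}$, which is at most
$2^\alpha L\nu(\mc O)$.

\subsection{Three condensates}
Let $B$ be the set of $\eta\in E_N$ which belong to $\mc O$ or have at
least three sites with more than $K$ particles. Let
$\mc E^\circ=\mc E\setminus B=\mc E\setminus\mc O$, and denote by
$\CAP$ the capacity of $\eta(t)$, as defined in Section \ref{aux}.

\begin{lemma}\label{three}
$\CAP(\mc E^\circ,B)\le C\e$.
\end{lemma}

\begin{proof}
We use a family of \emph{probes}. A probe is a triple
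$(\phi_1,\phi_2,\phi_3)$ of elements of $\mc H$ with disjoint supports.
Under {\bf (H1)} or {\bf (H3)}, take all triples of indicators of
distinct sites. Under {\bf (H2)}, take only those in which two of the
sites are within distance $16$. Add, in this case, the triples of tents
of a common scale $a$, with disjoint supports, two of whose centers are
within distance $18a$. Triples of indicators are given the scale $a=1$.

For any distinct $z_1,z_2,z_3$ there is a probe with $\phi_i(z_i)=1$
for all $i$. Indeed, under {\bf (H2)}, if their minimal distance is at
least $16$, choose $a$ so that it lies in $[8a,16a)$ and choose centers
within distance $a$ of the $z_i$. Thus $B\setminus\mc O$ is covered by
the sets
\[
B_\phi=\{\eta\in E_N\setminus\mc O:\text{ for each $i$ there is $z$
with }\phi_i(z)=1,\ \eta_z>K\}\;.
\]

Fix a probe of scale $a$. Let $\vartheta(u)=\min\{1,(4u-1)_+\}$ and
\[
V(\eta)=\prod_{i=1}^3\vartheta\Big(\frac1K\sum_z\phi_i(z)
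(\eta_z-\rho)\Big)\;.
\]
By \eqref{o1}, $V=1$ on $B_\phi$. Also by \eqref{o1}, if
$\eta\notin\mc O$ and $V(\eta)>0$, then each of the three supports
contains a site with $\eta_z>\ell$. So $V=0$ on $\mc E^\circ$. As each
support has at most $Ca$ sites,
\[
m\{\zeta:V_\zeta\not\equiv0\}\le Ca^3\ell^{2-3\alpha}/Z\;.
\]
For every $f$ and $\zeta$ we have
$\mf d(f,V_\zeta)^2\le CK^{-2}a^{-1}\mf d(f)$. For indicators this
follows from \eqref{point}. For tents it follows from Lemma
\ref{ring}(b), since
$\mf d(V_\zeta)\le CK^{-2}\sum_i\mf d(\phi_i)\le CK^{-2}a^{-1}$.

Let $h$ be the probability of hitting $B_\phi$ before $\mc E^\circ$. By
Lemma \ref{cap}, $\CAP(\mc E^\circ,B_\phi)=D(h)=D(h,V)$. By
\eqref{form}, the Cauchy--Schwarz inequality and \eqref{room},
\[
\CAP(\mc E^\circ,B_\phi)\le\frac{C\theta a^2\ell^{2-3\alpha}}{K^2Z}
\le\frac{Ca^2\e^{-12\alpha}M^{1-\alpha}}{\bar cL}
\le\frac{Ca^2\e^{8\alpha}}{\bar cL^2}\;\cdot
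\]
We sum over the probes. Under {\bf (H1)} or {\bf (H3)} the sum is at
most $C\e^{8\alpha}L/\bar c$. Here $L/\bar c\le2R$ in the first case,
and $L/\bar c\le C$ in the second by Lemma \ref{ring}(c). Under
{\bf (H2)} there are at most $C(L/a)^2$ probes of scale $a$, and
$\bar c\ge1/C$, so the sum is at most $C\e^{8\alpha}\log L$. Finally,
$\CAP(\mc E^\circ,\mc O\cap E_N)\le2^\alpha\theta L\nu(\mc O)$ by
symmetry of the capacity. Subadditivity concludes the proof.
\end{proof}

\subsection{A replacement lemma}
The next lemma shows that a second condensate with up to $3\e M$
particles hardly changes the mean of $F$, provided $\mc LF$ is bounded
in $L^1$. For a function $a$ of pairs of sites, consider the average
\[
\Av[a]=\frac1{\bar cL}\sum_{x\ne y}c(x,y)\,a(x,y)\;.
\]

\begin{lemma}\label{rep}
For every $F:E_N\to[-1,1]$,
\[
\Av\Big[\max_{0\le k\le3\e M}|\bar F_{xy}(k)-\bar F(x)|\Big]
\le C\e^{1/4}\,(1+\|\mc LF\|_1)\;.
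\]
\end{lemma}

\begin{proof}
Let $\Lambda=1+\|\mc LF\|_1$, so that $D(F)\le\Lambda$. For
$s\in\mc S$ put
\[
\mc I_s=\{k\ge0:s\le k+1<2s\}\;,\qquad
\mc J_s=\{k\ge0:s/4\le k+1\le4s\}\;,
\]
\[
\beta_s(x,y)=s^{1+\alpha}\sum_{k\in\mc I_s}\mu(k)
\{\bar F_{xy}(k+1)-\bar F_{xy}(k)\}^2\;.
\]
We have $\bar F(x)=\sum_k\mu(k)\bar F_{xy}(k)$,
$\mu\{k>3\e M\}\le C\e$ and
$\sum_{k\in\mc I_s}\mu(k)^{-1}\le Cs^{1+\alpha}$. So the maximum in the
statement is at most $C\e+C\sum_{s\in\mc S}\beta_s^{1/2}$. It is thus
enough to prove that
\begin{equation}\label{goal}
\Av[\beta_s]\le C\Lambda\,(s/M)^{1/2}\;,\qquad s\in\mc S\;.
\end{equation}

Fix $x$. To $\omega$ with $|\omega|\le N-1$ associate
$\zeta=\omega+(N-1-|\omega|)e_x$, and set
\[
\varphi_\omega(z)=\psi(\zeta_x/M)F_\zeta(z)-F^x(\omega)\;,\qquad
\mf e_x(\omega)=\mb 1\{M/5\le\zeta_x\le4M\}\,\mf d(F_\zeta)\;.
\]
Both are zero for other $\omega$. Then
\begin{equation}\label{phi}
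\begin{gathered}
\varphi_\omega(z)=F^x(\omega+e_z)-F^x(\omega)\quad\text{for }z\ne x\;,\\
|\varphi_\omega(x)|\le C/M\;,\qquad
\mf d(\varphi_\omega)\le\mf e_x(\omega)\;.
\end{gathered}
\end{equation}
In particular
$\bar F_{xy}(k+1)-\bar F_{xy}(k)=\mb E[\varphi_\omega(y)\,|\,\omega_y=k]$.

Let $\sigma_s(x,y)=s^{1+\alpha}\,\mb E[\mb 1\{\omega_y\in\mc J_s\}\mf e_x]$.
When $M/5\le\zeta_x\le4M$, Lemma \ref{stat} shows that $\mb P(\omega)$
and $Lm(\zeta)$ are within a constant factor of each other. For
$\zeta\notin\mc O$, \eqref{o3} bounds the number of pairs $(x,y)$ to
which $\zeta$ contributes, and the contribution of $\mc O$ is
negligible. Since $\bar c\,\theta=\Gamma IM^{1+\alpha}$, \eqref{form}
gives
\begin{equation}\label{count}
\frac1{\bar cL}\sum_{x\ne y}\sigma_s(x,y)
\le\frac{Cs^{1+\alpha}}{\bar c\,\theta}\Big(\frac Ms\Big)^\alpha\Lambda
\le C\Lambda\,\frac sM\;\cdot
\end{equation}

\smallskip\noindent\textbf{Cases (H1) and (H2).}
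By \eqref{phi}, $\varphi_\omega(y)^2\le2R(x,y)\mf e_x+CM^{-2}$. By
Jensen's inequality,
\[
\beta_s(x,y)\le2R(x,y)\sigma_s(x,y)+C(s/M)^2\;.
\]
The product $c(x,y)R(x,y)$ is at most $R=M^{o(1)}$ under {\bf (H1)},
and at most $C$ under {\bf (H2)} by Lemma \ref{ring}(b). As
$s/M\le3\e$, \eqref{goal} follows from \eqref{count}.

\smallskip\noindent\textbf{Case (H3).}
Now $c(x,y)R(x,y)$ is typically of order $L$, and the previous argument
fails. We test $\mc LF$ against a conditional expectation of $F$. Fix
$x\ne y$ and let $A$ be the arc $\{x+1,\dots,y\}$. Define the functions
of $\omega_A=(\omega_z)_{z\in A}$
\[
U=\mb E[F^x\,|\,\omega_A]\;,\qquad
v(z)=\mb E[\varphi_\omega(z)\,|\,\omega_A]\;,\quad z\in S\;.
\]
Since $\mb P$ is a product measure,
$U(\omega+e_z)-U(\omega)=v(z)\mb 1_A(z)$ for $z\ne x$. By \eqref{phi}
and convexity, $|v(x)|\le C/M$ and
$\mf d(v)\le\mb E[\mf e_x\,|\,\omega_A]$.

Write $\nabla W(k)=W(k+1)-W(k)$. Let $W(k)=W_0((k+1)/s)$, where $W_0$
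equals $1$ on $[1,2]$, equals $0$ outside $(1/2,3)$, and is linear in
between. Then $W=1$ on $\mc I_s$, $|\nabla W|\le C/s$, and both $W$ and
$\nabla W$ vanish outside $\mc J_s$. Let $q(k)=\psi(k/M)(k/M)^\alpha$,
so that $\mu(k)q(k)=\mu_M\psi(k/M)$ and $|\nabla q|\le C/M$. The test
function is
\[
T_{xy}(\eta)=q(\eta_x)\,W(\eta_y)\,U(\eta_A)\;.
\]
Up to an additive constant, the function $(T_{xy})_\zeta$ on $S$ equals
\begin{multline*}
q(\zeta_x)W(\omega_y)\,v\mb 1_A
+q(\zeta_x)\nabla W(\omega_y)U(\omega+e_y)\,\mb 1_y\\
+\nabla q(\zeta_x)W(\omega_y)U(\omega)\,\mb 1_x\;.
\end{multline*}
Insert this in \eqref{form}, and note that
\[
(Z/\mu_M)\,m(\zeta)q(\zeta_x)\,\mf d(F_\zeta,\cdot)
=\mb P(\omega)\,\mf d(\varphi_\omega,\cdot)\;.
\]
In the first term, conditioning on $\omega_A$ replaces $\varphi_\omega$
by $v$. The other two terms are bounded by means of \eqref{point}. We
obtain
\[
\Big|\frac{Z}{\theta\mu_M}D(F,T_{xy})
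-\mb E\big[W(\omega_y)\,\mf d(v,v\mb 1_A)\big]\Big|
\le\frac Cs\,\mb E\big[\mb 1\{\omega_y\in\mc J_s\}\,\mf e_x^{1/2}\big]\;.
\]
Since $\mu(\mc J_s)\le Cs^{1-\alpha}$, the right hand side is at most
$Cs^{-1-\alpha}\sigma_s^{1/2}$.

By Jensen's inequality,
$\beta_s\le s^{1+\alpha}\mb E[W(\omega_y)v(y)^2]$. Apply Lemma
\ref{ring}(c) to $v$, multiply by $W(\omega_y)$ and take expectations.
The result is
\[
\beta_s\le C\Big\{\frac{s^{1+\alpha}L}{\theta}\,|D(F,T_{xy})|
+\sigma_s^{1/2}+\sigma_s+\Big(\frac sM\Big)^2\Big\}\;.
\]
By \eqref{o3}, $\sum_{x\ne y}|T_{xy}|\le C(M/s)^\alpha$ outside
$\mc O$. Hence $\sum_{x\ne y}|D(F,T_{xy})|\le C(M/s)^\alpha\Lambda$. As
$c\le1$, the average of the first term is at most $C\Lambda s/M$. By
\eqref{count}, so is $\Av[\sigma_s]$. Since
$\Av[\sigma_s^{1/2}]\le\Av[\sigma_s]^{1/2}$, this proves \eqref{goal}.
\end{proof}

\subsection{The test function}
Fix a smooth nondecreasing function $\chi$, equal to $0$ on
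$(-\infty,1]$ and to $1$ on $[2,\infty)$. Define
$\Phi:\bb R\to[0,1]$ by $\Phi=0$ on $(-\infty,0]$, $\Phi=1$ on
$[1,\infty)$ and
\[
\Phi'(u)=I_\e^{-1}u^\alpha(1-u)^\alpha
\big\{\chi(u/\e)+\chi((1-u)/\e)-1\big\}\;,\qquad 0\le u\le1\;,
\]
where $I_\e=I+O(\e)$ is the normalizing constant. Then $\Phi=0$ on
$(-\infty,\e]$, $\Phi(1-u)=1-\Phi(u)$ and $|\Phi''|\le C$.

For $f:S\to[-1,1]$ and $\eta\in\bb N^S$ put
\begin{gather*}
u_{xy}(\eta)=\frac1M\sum_zh_{xy}(z)(\eta_z-\rho)\;,\\
V_{xy}(\eta)=f(y)+\{f(x)-f(y)\}\,\Phi(u_{xy}(\eta))\;.
\end{gather*}
On $E_N$ we have $u_{xy}+u_{yx}=1$, and therefore $V_{xy}=V_{yx}$.
Given $\eta\in E_N$, let $x$ be its most occupied site and $y$ the
second most occupied one. Set $V(\eta)=f(x)$ if $\eta_y\le\e M/4$, and
$V(\eta)=V_{xy}(\eta)$ otherwise. Then $|V|\le1$ and $V=f^\sharp$ on
$\mc E$.

\begin{proposition}\label{key}
If $F:E_N\to[-1,1]$ vanishes on $B$, then
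\[
\big|D(F,V)+\langle F,(\mf Lf)^\sharp\rangle\big|
\le C\e^{1/4}\,(1+\|\mc LF\|_1)\;.
\]
\end{proposition}

\begin{proof}
\textbf{Localization.}
Let $\mc X_{xy}$ be the set of $\xi\in\bb N^{S\setminus\{x,y\}}$ such
that $\max\xi\le K$ and
$|\sum_{z\ne x,y}\phi(z)(\xi_z-\rho)|\le2\tau$ for all $\phi\in\mc H$.
By Lemma \ref{typ} and \eqref{room}, $\mb P(\mc X_{xy})\ge1-C\e$. The
tube $\mc T_{xy}$ consists of the $\zeta\in E_{N-1}$ with
$\zeta_x,\zeta_y\ge\e M/2$ whose restriction to $S\setminus\{x,y\}$
lies in $\mc X_{xy}$. Tubes of different pairs $\{x,y\}$ are disjoint.
In a tube $\zeta_x+\zeta_y=M+O(\tau)$, so that
\begin{equation}\label{tube}
m(\mc T_{xy})\le CZ^{-1}M^{-\alpha}(\e M)^{1-\alpha}
\le C(\e M)^{1-\alpha}/L\;.
\end{equation}
If $\zeta\in\mc T_{xy}$, then $V_\zeta=(V_{xy})_\zeta$.

Suppose that $\zeta$ lies in no tube and that $F_\zeta\not\equiv0$.
Then $\zeta+e_{z_0}\notin B$ for some $z_0$. Let $x$ and $y$ be the
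most and the second most occupied sites of $\zeta$. The other sites
hold at most $K$ particles. Removing one particle, and the terms of $x$
and $y$, changes the sum in \eqref{o2} by $O(K)$. So the restriction of
$\zeta$ lies in $\mc X_{xy}$. Consequently $\zeta_y<\e M/2$,
$\zeta_x\ge M/2$ and $u_{yx}(\zeta+e_z)\le\e/2+O(\tau/M)<\e$ for every
$z$. It follows that $V_\zeta\equiv f(x)$. Thus only the tubes
contribute to \eqref{form}.

\smallskip\noindent\textbf{Linearization.}
Let $\zeta\in\mc T_{xy}$, $u=u_{xy}(\zeta)$ and $h=h_{xy}$. Then
$u_{xy}(\zeta+e_z)=u+h(z)/M$. Put $v=\Phi(u+h/M)-\Phi'(u)h/M$. By
Taylor's formula,
\[
|\mc R^*v(z)|\le\frac C{M^2}\Big\{|\mc R^*h(z)|
+\sum_{z'}r(z',z)\{h(z')-h(z)\}^2\Big\}\;.
\]
By \eqref{pot}, $\sum_z|\mc R^*v(z)|\le Cc(x,y)M^{-2}$. Now $\mc R^*v$
has sum zero, and the oscillation of $F_\zeta$ is at most
$\{R\,\mf d(F_\zeta)\}^{1/2}$. Therefore
\[
|\mf d(F_\zeta,v)|\le Cc(x,y)M^{-2}\{R\,\mf d(F_\zeta)\}^{1/2}\;.
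\]
By the Cauchy--Schwarz inequality, $c\le1$, \eqref{tube} and
\eqref{room}, the total contribution of these terms to $D(F,V)$ is at
most
\[
\frac{C\{R\,D(F)\}^{1/2}}{M^2}
\Big\{\theta\sum_{x\ne y}c(x,y)m(\mc T_{xy})\Big\}^{1/2}
\le C\Big\{\frac{R\,\e^{1-\alpha}}{M^2}D(F)\Big\}^{1/2}
\le C\e\,\|\mc LF\|_1^{1/2}\;.
\]
By \eqref{pot}, $\mf d(F_\zeta,h)=c(x,y)\{F_\zeta(x)-F_\zeta(y)\}$. Up
to the above error, $D(F,V)$ is thus equal to
\begin{equation}\label{main}
\frac\theta M\sum_{\{x,y\}}c(x,y)\{f(x)-f(y)\}
\sum_{\zeta\in\mc T_{xy}}m(\zeta)\,\Phi'(u_{xy}(\zeta))
\{F_\zeta(x)-F_\zeta(y)\}\;.
\end{equation}

\smallskip\noindent\textbf{Summation along a tube.}
Fix $x$, $y$ and the restriction $\xi\in\mc X_{xy}$. Let
$N'=N-1-|\xi|=M+O(\tau)$ and $k=\zeta_x$. Then $Mu_{xy}(\zeta)=k+a$,
where $a=O(\tau)$ does not depend on $k$. Let $F^\xi(k)$ be the value
of $F$ at the configuration with $k$ particles at $x$, $N'+1-k$ at $y$
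and $\xi$ elsewhere. Then
$F_\zeta(x)-F_\zeta(y)=F^\xi(k+1)-F^\xi(k)$, and
\[
m(\zeta)\Phi'(u_{xy}(\zeta))
=\frac{\mb P(\xi)\,w(k)}{Z\,\Gamma^2I_\e M^{2\alpha}}\;,
\]
where
\[
w(k)=\Big(\frac{k+a}k\Big)^\alpha\Big(\frac{M-k-a}{N'-k}\Big)^\alpha
\Big\{\chi\Big(\frac{k+a}{\e M}\Big)
+\chi\Big(\frac{M-k-a}{\e M}\Big)-1\Big\}\;.
\]
Compare $w$ with $w_0(k)=\chi(k/(\e M))+\chi((N'-k)/(\e M))-1$. Both
vanish near the ends of the range $\e M/2\le k\le N'-\e M/2$, and we
extend them by zero. In this range the first two factors of $w$ are
monotone and equal to $1+O(\e)$. The arguments of $\chi$ in $w$ and in
$w_0$ differ by constants of size $O(\e)$. Hence the total variation of
$w-w_0$ is $O(\e)$.

Let $\varsigma(i)=\chi(i/(\e M))-\chi((i-1)/(\e M))$. This is a
probability on the integers of $[0,3\e M]$, and
$w_0(k-1)-w_0(k)=\varsigma(N'+1-k)-\varsigma(k)$. As $|F|\le1$, a
summation by parts gives
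\[
\sum_kw(k)\{F^\xi(k+1)-F^\xi(k)\}
=\sum_i\varsigma(i)\{F^\xi(N'+1-i)-F^\xi(i)\}+O(\e)\;.
\]
For $i\le3\e M$ we have $F^\xi(N'+1-i)=F^x(\xi+ie_y)$ and
$F^\xi(i)=F^y(\xi+ie_x)$. Multiplied by $\mb P(\xi)$ and summed over
$\mc X_{xy}$, these give $\bar F_{xy}(i)+O(\e)$ and
$\bar F_{yx}(i)+O(\e)$. By Lemma \ref{stat},
\[
\frac{\theta}{Z\,\Gamma^2I_\e M^{1+2\alpha}}
=\frac{1+O(\e)}{\bar cL}\;\cdot
\]
Therefore \eqref{main} equals
\[
\Av\Big[\{f(x)-f(y)\}\sum_i\varsigma(i)\bar F_{xy}(i)\Big]+O(\e)\;.
\]
By Lemma \ref{rep} we may replace the sum over $i$ by $\bar F(x)$,
within the stated error. What remains is
$-L^{-1}\sum_x\bar F(x)\mf Lf(x)$. Since $L^{-1}\sum_x|\mf Lf(x)|\le2$,
Lemma \ref{stat} shows that this is
$-\langle F,(\mf Lf)^\sharp\rangle+O(\e)$.
\end{proof}

\subsection{Proof of Theorem \ref{t1}}
The bound \eqref{ta} has been proved already.

\smallskip\noindent\textbf{Proof of \eqref{tb}.}
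Let $\|\mf L\|$ be the norm of $\mf L$ on $\ell^\infty(S)$. It is at
most $2$ for torus walks and at most $4R$ in general. So it is at most
$M^{o(1)}$ in all three cases.

Take any $F_0:E_N\to[-1,1]$ and put
\[
F(\eta)=\bb E_\eta\int_0^{H_B}e^{-t}F_0(\eta(t))\,dt\;,\qquad
h(\eta)=\bb E_\eta\,e^{-H_B}\;.
\]
By Lemmas \ref{cap}(c), \ref{stat} and \ref{three},
\[
\|h\|_1\le\nu(E_N\setminus\mc E^\circ)+\CAP(\mc E^\circ,B)\le C\e\;.
\]
We have $|F|\le1-h$ and $|F-(1-\mc L)^{-1}F_0|\le h$. Outside $B$,
$F-\mc LF=F_0$ and $\mc Lh=h$. On $B$, $F=0$ and $h=1$, so that
$|\mc LF|\le-\mc Lh$. As $\mc Lh$ has mean zero,
$\|\mb 1_B\mc LF\|_1\le\|h\|_1$. It follows that
$\|F-\mc LF-F_0\|_1\le C\e$ and $\|\mc LF\|_1\le3$. By Proposition
\ref{key}, and since $\|V-f^\sharp\|_1\le C\e$,
\begin{align*}
\langle F_0,f^\sharp\rangle&=\langle F,V\rangle+D(F,V)+O(\e)\\
&=\langle F,(f-\mf Lf)^\sharp\rangle+O(\e^{1/4})\\
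&=\langle(1-\mc L)^{-1}F_0,(f-\mf Lf)^\sharp\rangle+O(\e^{1/4})\;.
\end{align*}
The error is uniform in $F_0$. Hence, by duality,
\[
\big\|(1-\mc L^*)^{-1}(f-\mf Lf)^\sharp-f^\sharp\big\|_1
\le C\e^{1/4}\|f\|_\infty\;.
\]
By \eqref{form}, the adjoint $\mc L^*$ generates the zero-range process
of the adjoint walk. This walk satisfies the same hypotheses, and has
the same capacities by Lemma \ref{cap}. We may thus exchange $\mc L$
and $\mc L^*$. The linear map
$\mc Uf=(1-\mc L)^{-1}(f-\mf Lf)^\sharp$ then satisfies
$\|\mc Uf-f^\sharp\|_1\le C\e^{1/4}\|f\|_\infty$.

We conclude as in the Trotter--Kato theorem. Since
\[
\mc L\,\mc Uf-\mc U\mf Lf
=(\mc Uf-f^\sharp)-\big(\mc U\mf Lf-(\mf Lf)^\sharp\big)\;,
\]
the derivative in $s$ of $e^{(t-s)\mc L}\,\mc Ue^{s\mf L}f$ has $L^1$
norm at most $C(1+\|\mf L\|)\e^{1/4}$. Here we used that $e^{t\mc L}$
contracts $L^1(\nu)$ and that $|e^{s\mf L}f|\le1$. Integrating over
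$[0,t]$,
\[
\|e^{t\mc L}f^\sharp-(e^{t\mf L}f)^\sharp\|_1
\le C(1+t)(1+\|\mf L\|)\,\e^{1/4}\;.
\]
As $\|f\circ\Psi-f^\sharp\|_1\le C\e\|f\|_\infty$, this gives
\eqref{tb}.

\smallskip\noindent\textbf{Proof of \eqref{tc}.}
A jump of $X$ from $x$ to $y$ is the end of a passage from $\mc E^x$ to
$\mc E^y$ with no visit to $\mc E$ in between. Let $J^\circ(x,y)$ be
the stationary frequency of the passages which avoid $B$, endpoints
included. Any other passage starts in $\mc O$, or starts in
$\mc E^\circ$ and reaches $B$. By Lemma \ref{three},
$\sum_{x\ne y}|J(x,y)-J^\circ(x,y)|\le C\e$. Let
$\bar J=\sum_{x\ne y}J(x,y)$.

Let now $F$ be equal to $f^\sharp$ on $\mc E^\circ$ and to $0$ on $B$,
with $\mc LF=0$ elsewhere. For $\eta\in\mc E^\circ\cup B$, the value
$\mc LF(\eta)$ is given by the generator of the trace process on this
set. The transitions of the trace between $\mc E^\circ$ and $B$ have
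total frequency $2\CAP(\mc E^\circ,B)\le C\e$. Hence
$\|\mc LF\|_1\le2\bar J+C\e$ and
\[
D(F,V)=\sum_{x\ne y}J(x,y)f(x)\{f(x)-f(y)\}+O(\e)\;.
\]
By stationarity $\sum_yJ(x,y)=\sum_yJ(y,x)$. So the last sum equals
$\frac12\sum J(x,y)\{f(x)-f(y)\}^2$. On the other hand, by Lemma
\ref{stat},
\[
-\langle F,(\mf Lf)^\sharp\rangle
=\tfrac12\Av\big[\{f(x)-f(y)\}^2\big]+O(\e)\;.
\]
By Proposition \ref{key}, the left hand side of \eqref{tc} is at most
$C\e^{1/4}(1+\bar J)$. Let the values $f(x)$ be independent uniform
signs and take expectations. This gives
$2|\bar J-1|\le C\e^{1/4}(1+\bar J)$. Hence $\bar J\le2$ for large $N$,
and \eqref{tc} follows. \qed

\section{Markov processes}\label{aux}

We collect here the facts on Markov chains used above.

\subsection{Capacities}
Consider an irreducible chain on a finite set, with rates $q$,
generator $\mc G$ and an invariant measure $\mf m$, not necessarily
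normalized. For disjoint sets $A\ne\emptyset$ and $A'$, let $h$ be the
probability of hitting $A'$ before $A$, and put
\[
\CAP(A,A')=\sum_{\eta\in A}\mf m(\eta)\sum_{\eta'}q(\eta,\eta')h(\eta')\;.
\]
For the walk and the counting measure, $\CAP(\{x\},\{y\})=c(x,y)$. The
next lemma is standard; see \cite{gal}.

\begin{lemma}\label{cap}
\textup{(a)} If $V=0$ on $A$ and $V=1$ on $A'$, then
$\CAP(A,A')=\langle-\mc Gh,V\rangle_{\mf m}$. The capacity is
symmetric, and is the same for the adjoint chain.

\textup{(b)} It is monotone and subadditive in $A'$.

\textup{(c)} If $\mf m$ is a probability, the stationary chain starts
in $A$ and hits $A'$ by time $t$ with probability at most
$t\,\CAP(A,A')$.
\end{lemma}

\begin{proof}
The function $\mc Gh$ has mean zero and vanishes outside $A\cup A'$.
Hence $\CAP(A,A')=\sum_A\mf m\,\mc Gh=-\sum_{A'}\mf m\,\mc Gh$. This
gives the formula and the symmetry. Taking for $V$ the analogue of $h$
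for the adjoint chain gives the last claim of (a). Part (b) holds
because $h$ is monotone and subadditive in $A'$. For (c), note that
$t\,\CAP(A,A')$ is the expected number of jumps from $A$ in $[0,t]$
after which $A'$ is hit before $A$.
\end{proof}

\subsection{Random walks on the ring}

\begin{lemma}\label{ring}
Consider a torus walk with $d=1$, and let $x\ne y$.

\textup{(a)} $C^{-1}\dist(x,y)\le R(x,y)\le C\dist(x,y)$.

\textup{(b)} If $b=0$, then $\mf d(f,v)^2\le C\mf d(f)\mf d(v)$ for all
$f$ and $v$. Moreover $c(x,y)R(x,y)\le C$, and so
$c(x,y)\le C/\dist(x,y)$.

\textup{(c)} If $b\ne0$ and $A=\{x+1,\dots,y\}$, then for all
$v:S\to\bb R$,
\[
v(y)^2\le-\frac4b\,\mf d(v,v\mb 1_A)+C\{v(x)^2+\mf d(v)\}\;.
\]
Moreover $c(x,y)\ge1/C$.
\end{lemma}

\begin{proof}
The form $\mf d$ is diagonal in the Fourier basis, with symbol
$\lambda$. By \eqref{sym}, $\mf d(v)$ is comparable to
$\sum_z\{v(z+1)-v(z)\}^2$. This proves (a).

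If $b=0$, then $|\lambda|\le C\Re\lambda$, which gives the first claim
of (b). By \eqref{pot},
\[
c(x,y)^2\{f(x)-f(y)\}^2=\mf d(f,h_{xy})^2\le C\,c(x,y)\,\mf d(f)\;,
\]
which gives the second.

For (c), extend $v$ periodically and write
\[
\mf d(v,v\mb 1_A)=\frac12\sum_kp(k)\sum_{z\in A}
\Big[\{v(z)-v(z+k)\}^2+v(z)^2-v(z+k)^2\Big]\;.
\]
The squared differences contribute a number between $0$ and $\mf d(v)$.
The sum over $A$ of $v(z)^2-v(z+k)^2$ telescopes to $|k|$ terms of the
form $\operatorname{sgn}(k)\{v(x+i)^2-v(y+i)^2\}$, with $|i|\le|k|$.
For such $i$ we have $|v(z+i)-v(z)|\le C\mf d(v)^{1/2}$. Hence
\[
\Big|\mf d(v,v\mb 1_A)+\frac b2\{v(y)^2-v(x)^2\}\Big|
\le C\mf d(v)+C\{|v(x)|+|v(y)|\}\,\mf d(v)^{1/2}\;.
\]
Divide by $|b|/2$. By Young's inequality, the right hand side is then
at most $v(y)^2/2+C\{v(x)^2+\mf d(v)\}$. This gives the inequality in
(c). Finally, take $v(z)=P_z[H_y<H_x]$. By Lemma \ref{cap}(a),
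$\mf d(v,v\mb 1_A)=\mf d(v)=c(x,y)$, and the inequality yields
$1\le Cc(x,y)$.
\end{proof}

\end{document}
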